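# A Morita theorem for simple-minded systems, and the simple-image problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $w\ge1$ and over every perfect field, we show that pretriangulated dg categories with a $w$-simple-minded system correspond bijectively to reduced $w$-self-injective dg categories, and that the correspondence is also bijective on equivalences. Fushimi proved the existence statement for finite systems with $w\geq2$ over an algebraically closed field of characteristic zero. The case $w=1$ characterizes stable module categories of self-injective algebras. It solves the reconstruction problem of Rickard and Rouquier for stable equivalences of Morita type, and the strong simple-image problem of Chan, Koenig and Liu.

## 1. Introduction

Throughout, $k$ is a field, $D=\operatorname{Hom}_k(-,k)$, categories and functors are $k$-linear, and modules are right modules. We write $\operatorname{Hom}^n(X,Y)=\operatorname{Hom}(X,\Sigma^nY)$ and fix an integer $w\ge1$.

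### Definitions

A family $(L_i)_{i\in J}$ of objects of a triangulated category $\mathcal T$ is a **$w$-simple-minded system** ($w$-SMS) if:

- **(S1)** each $\operatorname{End}(L_i)$ is a finite-dimensional division algebra, and $\operatorname{Hom}(L_i,L_j)=0$ for $i\ne j$;
- **(S2)** $\operatorname{Hom}^n(L_i,L_j)=0$ for $-w<n<0$;
- **(S3)** $\mathcal T$ is the closure of $\{\Sigma^nL_i: i\in J,\ 0\le n<w\}$ under extensions and direct summands.

The generation conditions of [KL, CKL, J, F] imply (S3). The system is **separable** if each $\operatorname{End}(L_i)$ is a separable $k$-algebra. This is automatic if $k$ is perfect.

A dg category $B$ with object set $J$ is **locally bounded** if:

- $H^{>0}B=0$;
- the objects of $H^0B$ are pairwise non-isomorphic and have local endomorphism algebras;
- $\bigoplus_j\big(H^*B(i,j)\oplus H^*B(j,i)\big)$ is finite-dimensional for each $i$.

For finite $J$, this amounts to a basic proper non-positive dg algebra. Let $\mathcal D^b(B)$ be the dg derived category of modules with finite-dimensional total cohomology. It contains $P_i=B(-,i)$, $I_i=DB(i,-)$ and the simple modules $S_i$. Let $\operatorname{sg}B=\mathcal D^b(B)/\operatorname{per}B$ be the dg quotient.

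Following [J], a locally bounded $B$ is **$w$-self-injective** if $\operatorname{add}\{P_i\}=\operatorname{add}\{\Sigma^{w-1}I_i\}$. It is **separable** if every $\operatorname{End}(S_i)$ is separable. It is **reduced** if $S_i\not\cong P_i$ for all $i$, which is automatic when $B$ is $w$-self-injective with $w\ge2$.

For $w=1$ and finite $J$, a $w$-self-injective $B$ has cohomology only in degree zero. It is then an ordinary finite-dimensional self-injective algebra, with $H^0\operatorname{sg}B=\underline{\operatorname{mod}}\,B$. In this case "reduced" means that $B$ has no semisimple block.

### Previous results

Jin [J] proved that the simple modules of a $w$-self-injective dg algebra form a $w$-SMS in its singularity category. The best converse I know is Fushimi's [F, Theorem A], where $d=-w$. It assumes that $k$ is algebraically closed of characteristic zero and that $w\ge2$. It realizes every Hom-finite algebraic triangulated category with a finite $w$-SMS, together with its enhancement, in this way. Uniqueness of the dg algebra is not addressed there.

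The excluded case $w=1$ is the classical one.

- Rickard and Rouquier [RR] asked whether a self-injective algebra $B$ can be reconstructed from the images of its simple modules under a stable equivalence. They reconstructed the graded algebra associated with the radical filtration. They also asked for an obstruction theory for the existence of $B$, and suggested using $A_\infty$-algebras.
- Linckelmann [L] showed that, for stable equivalences of Morita type, these images determine $B$ up to Morita equivalence. His result does not construct $B$.
- Chan, Koenig and Liu [CKL, §2] posed the *simple-image problem*: is every 1-SMS over a self-injective algebra the image of the simple modules of some algebra under a stable equivalence? The strong form asks for an equivalence of Morita type. They solved both forms for representation-finite algebras over an algebraically closed field.
- Chen and Xing [CX] recently solved the analogous problem for quadratic monomial algebras.

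To my knowledge, the problem was open for general self-injective algebras.

### New results

**Theorem A.** Let $k$ be any field and $w\ge1$.

1. Let $\mathcal C$ be a pretriangulated dg category with a separable $w$-SMS $(L_i)_{i\in J}$ in $H^0\mathcal C$. Then there are a reduced separable $w$-self-injective $B$ with object set $J$ and a quasi-equivalence $\operatorname{sg}B\to\mathcal C$ sending $S_i$ to $L_i$. Conversely, for every such $B$, the $S_i$ form a separable $w$-SMS in $\operatorname{sg}B$.
2. Let $B,B'$ be reduced, separable and $w$-self-injective. Then $f\mapsto\operatorname{sg}f$ is a bijection from isomorphism classes of quasi-equivalences $B\to B'$ to isomorphism classes of quasi-equivalences $\operatorname{sg}B\to\operatorname{sg}B'$ mapping the simples onto the simples. In particular, $B$ in (1) is unique up to quasi-equivalence.
3. In (1), there is an isomorphism $D\mathcal C(X,Y)\cong\Sigma^{-w}\mathcal C(Y,X)$ in the derived category of $\mathcal C$-bimodules if and only if $B\cong\Sigma^{w-1}DB$ in the derived category of $B$-bimodules.

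Part (1) extends Fushimi's theorem to $w=1$, to all perfect fields and to infinite systems, and it does not assume Hom-finiteness. Part (2) turns the realization into a classification. Part (3) is a bimodule counterpart of [F, Theorem C] in this generality. Section 7 shows that separability cannot be dropped.

In particular, *an algebraic triangulated category over a perfect field is the stable module category of a finite-dimensional self-injective algebra if and only if it has a finite 1-SMS.*

Recall that a stable equivalence **of Morita type** is one induced by $-\otimes_\Gamma X$, where ${}_\Gamma X_\Lambda$ and ${}_\Lambda Y_\Gamma$ are finite-dimensional bimodules, projective on each side, such that $X\otimes_\Lambda Y\cong\Gamma\oplus(\text{projective})$ and $Y\otimes_\Gamma X\cong\Lambda\oplus(\text{projective})$ as bimodules.

**Theorem B.** Let $k$ be perfect, and let $\Lambda,\Gamma$ be finite-dimensional self-injective algebras without semisimple blocks.

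1. Every 1-SMS in $\underline{\operatorname{mod}}\,\Lambda$ is the image of the simple $B$-modules under a stable equivalence of Morita type. Here $B$ is a basic self-injective algebra without semisimple blocks, unique up to isomorphism.
2. An equivalence $\underline{\operatorname{mod}}\,\Gamma\to\underline{\operatorname{mod}}\,\Lambda$ is isomorphic to one of Morita type if and only if it is isomorphic to one induced by a quasi-equivalence $\operatorname{sg}\Gamma\to\operatorname{sg}\Lambda$.
3. Every equivalence $\underline{\operatorname{mod}}\,\Gamma\to\underline{\operatorname{mod}}\,\Lambda$, triangulated or not, is isomorphic to a stable equivalence mapping simples onto simples, followed by one of Morita type.

The Auslander–Reiten conjecture on stable equivalences asserts that stably equivalent finite-dimensional algebras have the same number of non-projective simple modules. We do not prove it, but we reduce it to Morita type.

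**Corollary C.** Over an algebraically closed field, the following are equivalent.

1. The conjecture holds for all finite-dimensional algebras.
2. It holds for stable equivalences of Morita type between self-injective algebras.
3. For each self-injective algebra, all 1-SMSs in its stable category have the same cardinality.

### Method

Two ideas come from [F]: truncating the derived endomorphisms of the system to a positive dg algebra, and taking cones of lifted isomorphisms. The proof in [F] uses injective envelopes in the extension closure of the $L_i$, which is an abelian length category when $w\ge2$. For $w=1$ this closure is all of $\mathcal T$, so that argument is unavailable. We instead obtain the projective objects by lifting the identity $L_i\cong\Sigma(\Sigma^{-1}L_i)$. To lift functors, we apply the truncation a second time, inside a homotopy fibre product.

## 2. Preliminaries

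Triangulated terminology for a dg category refers to its homotopy category. We write $\mathcal C(X,Y)$ for morphism complexes. Functors between dg categories are quasi-functors, that is, bimodules with quasi-representable values. They form a full subcategory $\operatorname{rep}(\mathcal A,\mathcal C)$ of the derived category of bimodules. We use the following standard facts [Dr, K, Ta, To].

**(D1)** A quasi-functor is represented by a dg functor after cofibrant replacement of its source.

**(D2)** Let $\operatorname{tri}A$ be the pretriangulated hull of $A$. If $\mathcal C$ is pretriangulated, restriction $\operatorname{rep}(\operatorname{tri}A,\mathcal C)\to\operatorname{rep}(A,\mathcal C)$ is an equivalence.

**(D3)** A dg quotient $q:\mathcal D\to\mathcal D/\mathcal N$ enhances the Verdier quotient. It identifies $\operatorname{rep}(\mathcal D/\mathcal N,\mathcal C)$ with the full subcategory of quasi-functors killing $\mathcal N$. Restriction along $q$ is fully faithful on derived categories of bimodules, and there is a triangle of $\mathcal D$-bimodules
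$$\mathcal D(-,Y)\otimes^{\mathbf L}_{\mathcal N}\mathcal D(X,-)\to\mathcal D(X,Y)\to(\mathcal D/\mathcal N)(qX,qY)\to .$$

**(D4)** Dg functors $F:\mathcal D\to\mathcal S$ and $q:\mathcal D'\to\mathcal S$ have a homotopy fibre product $\mathcal W$, whose projections satisfy $Fp\cong qp'$. Its objects are triples $(X,Y,\phi)$ with $\phi:FX\to qY$ a homotopy equivalence. Its morphism complexes are the homotopy pullbacks, with underlying graded spaces
$$\mathcal D(X_1,X_2)\oplus\mathcal D'(Y_1,Y_2)\oplus\Sigma^{-1}\mathcal S(FX_1,qY_2).$$
The third summands form a dg ideal of square zero.

### 2.1. Positive truncation

Call a dg category $A$ **positive** if $A^{<0}=0$, $dA^0=0$, $A^0(i,j)=0$ for $i\neq j$, and each $A^0(i,i)$ is a separable division algebra.

**Lemma 2.1.** Let $(X_i)_{i\in J}$ be nonzero objects of a dg category $\mathcal W$. Let $\rho_i:\ell_i\to\operatorname{End}(X_i)$ be unital homomorphisms from separable division algebras. Then there are a positive dg category $A$ with $A^0(i,i)=\ell_i$ and a quasi-functor $u:A\to\mathcal W$, $i\mapsto X_i$, which induces the $\rho_i$ on $H^0$ and isomorphisms
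$$H^nA(i,j)\cong H^n\mathcal W(X_i,X_j)\qquad(n\ge1).$$

*Proof.* We first make each action $\rho_i$ strict. Drop the index and put $h=\mathcal W(-,X)$. By separability, choose $\sum a_s\otimes b_s\in\ell\otimes\ell$ with
$$\sum a_sb_s=1,\qquad \sum xa_s\otimes b_s=\sum a_s\otimes b_sx\quad(x\in\ell).$$
In the derived category of $\ell$-$\mathcal W$-bimodules, $\ell\otimes h$ has endomorphism algebra $\ell^{\rm op}\otimes\operatorname{End}(X)$. The element $\epsilon=\sum a_s\otimes\rho(b_s)$ of this algebra is idempotent. It splits, because the derived category has countable coproducts. Let $Y$ be a cofibrant bimodule representing its image.

On cohomology, $\epsilon=\sigma\mu$, where
$$\mu(x\otimes m)=\rho(x)m,\qquad \sigma(m)=\sum a_s\otimes\rho(b_s)m.$$
Both maps are $\ell$-linear and $\mu\sigma=1$. Hence $h\xrightarrow{1\otimes-}\ell\otimes h\to Y$ is an isomorphism in the derived category of $\mathcal W$, and it identifies $\rho$ with the action of $\ell$ on $Y$. Moreover, $Y$ is cofibrant as a $\mathcal W$-module.

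Now let $R(i,j)$ be the complex of $\mathcal W$-linear maps $Y_i\to Y_j$. It computes $\mathcal W(X_i,X_j)$, and $\ell_i\subset Z^0R(i,i)$. Since $\ell_j\otimes\ell_i^{\rm op}$ is semisimple, there are bimodule decompositions $R^1(i,j)=dR^0(i,j)\oplus V(i,j)$.

Define $A\subset R$ by taking the $\ell_i$ in degree $0$, $V$ in degree $1$, and $R^n$ in each degree $n\geq2$. This is a positive dg subcategory. We have $Z^1R\cap V\cong H^1R$ and $dV=dR^1$, so $H^nA\cong H^nR$ for $n\geq 1$. Let $u$ be the quasi-functor $i\mapsto Y_i$. ∎

The next lemma is well known. The argument is that of [RR, §3.2].

**Lemma 2.2.** If $A$ is positive, then $\operatorname{tri}A$ has a bounded t-structure whose heart is a length category. Its simple objects are the representable modules $S_i$.

*Proof.* Every object lies in an extension product $\Sigma^{n_1}S_{i_1}*\cdots*\Sigma^{n_m}S_{i_m}$. If $n_t<n_{t+1}$, the connecting map between these two factors is zero or invertible, so the factors can be swapped or deleted. We may therefore assume $n_1\ge\dots\ge n_m$.

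Since $\operatorname{Hom}^{<0}(S_i,S_j)=0$, it follows that the extension closures of $\{\Sigma^{\ge0}S_i\}$ and $\{\Sigma^{\le0}S_i\}$ form a bounded t-structure. Its heart is the extension closure of the $S_i$. A nonzero subobject of $S_i$ contains some $S_j$, and a nonzero map $S_j\to S_i$ is invertible. So $S_i$ is simple. ∎

### 2.2. Derived projectives

Let $\mathcal D$ have a bounded t-structure with length heart $\mathcal H$ and simple objects $S_i$. A triangulated category with a bounded t-structure is idempotent complete [LC].

Call $P$ **derived projective** if $\operatorname{Hom}^n(P,S_i)=0$ for all $i$ and all $n\ne0$. Define derived injectives dually.

For a derived projective $P$ we have $\operatorname{Hom}^n(P,\mathcal H)=0$ for $n\neq0$. Mapping $P$ to its top cohomology shows that $P\in\mathcal D^{\le0}$. The truncation triangles of $X$ then give
$$\operatorname{Hom}^n(P,X)\cong\operatorname{Hom}_{\mathcal H}(H^0P,H^nX).\tag{2.1}$$
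Thus $H^0P$ is projective, and $H^0$ is fully faithful on derived projectives. If $P$ is indecomposable, then $H^0P$ is the projective cover of a unique $S_i$, and $i$ determines $P$. We write $P=P_i$, and dually $I_i$.

Suppose that all $P_i$ exist, and put $\mathcal P=\operatorname{add}\{P_i\}$. By (2.1), for $X\in\mathcal D^{\le b}$ there is a map
$$\Sigma^{-b}P\to X,\quad P\in\mathcal P,\quad\text{surjective on }H^b.\tag{2.2}$$
Its cone lies in $\mathcal D^{\le b-1}$. Iterating gives, for every $n$, a triangle
$$Q\to X\to X'\to\Sigma Q,\qquad Q\in\operatorname{thick}\mathcal P,\quad X'\in\mathcal D^{\le-n}.\tag{2.3}$$

All this applies to $\mathcal D^b(B)$ with its standard t-structure, for $B$ locally bounded. The notation is consistent, because $\operatorname{Hom}^n(P_i,X)=H^nX(i)$ and $\operatorname{Hom}^n(X,I_i)=DH^{-n}X(i)$. By (2.3), $\mathcal D^b(B)$ is Hom-finite, hence Krull–Schmidt.

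The following recognition lemma is of a standard kind; compare [P].

**Lemma 2.3.** Let $\mathcal D$ be a Hom-finite pretriangulated dg category with a t-structure as above. Suppose that all $P_i$ and $I_i$ exist and that $\mathcal P=\operatorname{add}\{\Sigma^{w-1}I_i\}$. Then the full dg subcategory $B$ on the $P_i$ is $w$-self-injective, and $GX=\mathcal D(-,X)|_B$ defines a quasi-equivalence $\mathcal D\to\mathcal D^b(B)$ preserving the $S_i$, $P_i$ and $I_i$.

*Proof.* The spaces $\bigoplus_{j,n}\operatorname{Hom}^n(P_j,X)$ and $\bigoplus_{j,n}\operatorname{Hom}^n(X,I_j)$ are finite-dimensional for simple $X$, hence for all $X$. Together with (2.1), this shows that $B$ is locally bounded and that $G$ lands in $\mathcal D^b(B)$. By (2.1), $G$ is t-exact and $GS_i$ is the simple module at $i$.

By Yoneda's lemma, $G$ is bijective on $\operatorname{Hom}(Q,Y)$ for $Q\in\operatorname{thick}\mathcal P$. Given $X$ and $Y$, take $n$ large in (2.3). Then $\operatorname{Hom}(X,Y)\cong\operatorname{Hom}(Q,Y)$, and the same holds after applying $G$. So $G$ is fully faithful. It is dense because the simples generate $\mathcal D^b(B)$. It therefore preserves the $I_i$, and $B$ is $w$-self-injective. ∎

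### 2.3. The singularity category

For dg algebras over an algebraically closed field, the next lemma is in [J]. We prove it in our generality by the method of [IY].

**Lemma 2.4.** Let $B$ be $w$-self-injective. Put $\mathcal D=\mathcal D^b(B)$ and $\mathcal F=\mathcal D^{[1-w,0]}$, and let $q:\mathcal D\to\operatorname{sg}B$ be the quotient functor.

- (a) Every object of $\operatorname{sg}B$ is isomorphic to $qX$ for some $X\in\mathcal F$.
- (b) For $X,Y\in\mathcal F$, the map $\operatorname{Hom}^n(X,Y)\to\operatorname{Hom}^n(qX,qY)$ is bijective for $n\geq1$. For $n=0$ it is surjective, and its kernel consists of the maps factoring through $\mathcal P$.
- (c) If $B$ is reduced, the $qS_i$ form a $w$-SMS, and $\operatorname{End}(qS_i)\cong\operatorname{End}(S_i)$.

Thus $H^0\operatorname{sg}B=\mathcal F/[\mathcal P]$, which is the category $\underline{\operatorname{CM}}\,B$ of [J, F].

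*Proof.* Self-injectivity gives $\mathcal P\subset\mathcal F$. It also gives
$$\operatorname{Hom}^{>0}(\mathcal D^{\ge1-w},\mathcal P)=0=\operatorname{Hom}^{>0}(\mathcal P,\mathcal D^{\le0}).\tag{2.4}$$

(a) Let $X\in\mathcal D^{[a,b]}$ with $a\le1-w$ and $b\ge0$. If $b>0$, the cone of (2.2) lies in $\mathcal D^{[a,b-1]}$. If $a<1-w$, the dual construction gives an object of $\mathcal D^{[a+1,b]}$. Neither operation changes $qX$. Iterate.

(b) Let $X\in\mathcal D^{\ge1-w}$ and $Y\in\mathcal D^{\le0}$. We may form the Verdier quotient using the triangulated subcategory generated by $\mathcal P$. Since $\operatorname{Hom}^{>0}(\mathcal P,\mathcal P)=0$, each object $Q$ of this subcategory lies in a triangle $Q'\to Q\to Q''\to\Sigma Q'$ with
$$Q'\in\Sigma^{-m}\mathcal P*\cdots*\mathcal P,\qquad Q''\in\Sigma\mathcal P*\cdots*\Sigma^m\mathcal P$$
for some $m$. By (2.4), every map $X\to Q$ factors through $Q'$, every map $Q'\to Y$ factors through $\mathcal P$, and $\operatorname{Hom}(Q',\Sigma Y)=0$.

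A map $X\to Y$ killed by $q$ factors through some $Q$, and hence through $\mathcal P$.

For surjectivity, write a morphism as $q(s)^{-1}q(f)$, with $f:X\to Z$ and a triangle $Y\xrightarrow{s}Z\to Q\to\Sigma Y$. The composite $X\to Z\to Q$ lifts to $g:X\to Q'$, and $Q'\to Q$ lifts to $h:Q'\to Z$. Then $f-hg=sf'$ for some $f':X\to Y$, and $q(f')=q(s)^{-1}q(f)$.

For $n\geq1$, apply this with $\Sigma^nY$ in place of $Y$, and use $\operatorname{Hom}(\mathcal P,\Sigma^nY)=0$.

(c) Since $S_i\notin\mathcal P$, part (b) gives $qS_i\ne0$. Applying (b) to $\Sigma^nS_i$ and $S_j$ for $0\le n<w$ gives (S1), (S2) and the claim on endomorphisms. Part (a) gives (S3). ∎

## 3. Proof of Theorem A(1)

The converse statement is Lemma 2.4(c). So let $(L_i)$ be a separable $w$-SMS in $\mathcal T=H^0\mathcal C$.

**Step 1: $\mathcal T$ is Hom-finite.** Consider the objects $X$ such that $\operatorname{Hom}(X,L_j)$ is finite-dimensional for every $j$. This class is closed under extensions and summands. By (S1) and (S2), it contains $\Sigma^nL_i$ for $0\le n<w$. By (S3), it is all of $\mathcal T$. So every $\operatorname{Hom}(X,\Sigma^nL_j)$ is finite-dimensional. Now apply (S3) in the second variable.

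**Step 2: comparison of morphisms.** Apply Lemma 2.1 to the $L_i$, with $\rho_i$ the identity of $\operatorname{End}(L_i)$. By (D2), we obtain
$$\pi:\mathcal D=\operatorname{tri}A\to\mathcal C,\qquad \pi S_i=L_i.$$
Give $\mathcal D$ the t-structure of Lemma 2.2 and put $\mathcal F=\mathcal D^{[1-w,0]}$. By Step 1, $\mathcal D$ is Hom-finite, hence Krull–Schmidt.

Let $C(X,Y)$ be the cone of $\mathcal D(X,Y)\to\mathcal C(\pi X,\pi Y)$. For $X=S_i$ and $Y=S_j$, this map is injective on cohomology, and it is bijective in degrees $>-w$. So $C(S_i,S_j)$ has cohomology in degrees $\le-w$.

For $0\le a,b<w$, it follows that $C(\Sigma^aS_i,\Sigma^bS_j)$ has cohomology in degrees $\le a-b-w\le-1$. Since $C$ is exact in each variable, $H^{\ge0}C(X,Y)=0$ for all $X,Y\in\mathcal F$. Hence, for $X,Y\in\mathcal F$,
$$\operatorname{Hom}^n(X,Y)\to\operatorname{Hom}^n(\pi X,\pi Y)\ \text{ is bijective for }n\ge1\text{ and surjective for }n=0.\tag{3.1}$$

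**Step 3: $\pi:\mathcal F\to\mathcal T$ is dense.** The essential image contains $\Sigma^nL_i$ for $0\le n<w$. It is closed under extensions, because connecting morphisms lift by (3.1). It is closed under summands, because idempotents lift along the surjection of finite-dimensional algebras $\operatorname{End}(X)\to\operatorname{End}(\pi X)$ and split in $\mathcal F$. Now use (S3).

**Step 4: projectives and injectives.** Put $\mathcal N=\{N\in\mathcal F:\pi N=0\}$. For $N\in\mathcal N$ and $n\neq0$,
$$\operatorname{Hom}^n(N,S_i)=0=\operatorname{Hom}^n(\Sigma^{w-1}S_i,N).$$
For $n>0$ this follows from (3.1), and for $n<0$ it follows from the t-structure. So $N$ is derived projective and $\Sigma^{1-w}N$ is derived injective.

Fix $i$. By Step 3, there are $Y\in\mathcal F$ and an isomorphism $L_i\cong\Sigma\pi Y$. Lift it by (3.1) to $\delta:S_i\to\Sigma Y$, and form a triangle
$$Y\to N\to S_i\xrightarrow{\ \delta\ }\Sigma Y.$$
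Then $N\in\mathcal N$. The map $N\to S_i$ is nonzero, since otherwise $S_i$ would be a summand of $\Sigma Y\in\mathcal D^{\le-1}$. So some indecomposable summand of $N$ has a nonzero map to $S_i$. Therefore $P_i$ exists and lies in $\mathcal N$.

Dually, choose $Y'\in\mathcal F$ with $\pi Y'\cong\Sigma^wL_i$. Lifting this isomorphism gives a triangle
$$\Sigma^{w-1}S_i\to N'\to Y'\to\Sigma^wS_i$$
with $N'\in\mathcal N$. Its first map is nonzero, since $\Sigma^wS_i$ is not a summand of $Y'\in\mathcal D^{\ge1-w}$. So $I_i$ exists and $\Sigma^{w-1}I_i\in\mathcal N$. Altogether,
$$\operatorname{add}\{P_i\}=\mathcal N=\operatorname{add}\{\Sigma^{w-1}I_i\}.$$

By Lemma 2.3, $\mathcal D\simeq\mathcal D^b(B)$ with $B$ $w$-self-injective. It is separable because $\operatorname{End}(S_i)=\operatorname{End}(L_i)$. It is reduced because $\pi S_i\ne0=\pi P_i$.

**Step 5: the quotient.** By (D3), $\pi$ induces $\bar\pi:\operatorname{sg}B\to\mathcal C$. By Lemma 2.4(a), every object of $\operatorname{sg}B$ comes from $\mathcal F$. Thus $\bar\pi$ is full by (3.1), dense by Step 3, and kills no nonzero object by Step 4. In particular, it reflects isomorphisms.

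Suppose that $\bar\pi f=0$, and take a triangle $X\xrightarrow{f}Y\xrightarrow{g}Z\to\Sigma X$. Then $\bar\pi g$ is a split monomorphism. By fullness, there is $h$ with $\bar\pi(hg)=1$. So $hg$ is invertible, and $gf=0$ gives $f=0$. Hence $\bar\pi$ is a quasi-equivalence. ∎

For $w=1$ the proof gives an explicit reconstruction: $\operatorname{mod}B$ is the extension closure of the representable modules in the derived category of the truncation $A$.

## 4. Lifting functors, and proof of Theorem A(2)

**Proposition 4.1.** Let $B$ be separable and locally bounded, and let $B'$ be $w$-self-injective. Put $\mathcal D=\mathcal D^b(B)$ and $\mathcal D'=\mathcal D^b(B')$, and let $q:\mathcal D'\to\mathcal S=\operatorname{sg}B'$ be the quotient functor. Let $\mathcal F',\mathcal P'\subset\mathcal D'$ be as in Lemma 2.4.

Let $F:\mathcal D\to\mathcal S$ be a quasi-functor. Choose $M_i\in\mathcal F'$, with no nonzero summand in $\mathcal P'$, such that $qM_i\cong FS_i$. Then there is a quasi-functor $\widetilde F:\mathcal D\to\mathcal D'$, unique up to isomorphism, with $q\widetilde F\cong F$ and $\widetilde FS_i\cong M_i$ for all $i$.

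*Proof.* The $M_i$ exist by Lemma 2.4(a). Lemma 2.4(b) and the Krull–Schmidt property give two facts.

- (i) The cone of $\mathcal D'(M_i,M_j)\to\mathcal S(qM_i,qM_j)$ has cohomology in degrees $\le-1$.
- (ii) The map $\operatorname{End}(M_i)\to\operatorname{End}(qM_i)$ is surjective with nilpotent kernel.

*Existence.* Using (D1), form the homotopy fibre product $\mathcal W$ of $F$ and $q$. Choose homotopy equivalences $\phi_i:FS_i\to qM_i$ and put $X_i=(S_i,M_i,\phi_i)$. The map
$$p:\mathcal W(X_i,X_j)\to\mathcal D(S_i,S_j)$$
is a homotopy base change of the map in (i), so it has the same cone. It is therefore bijective on $H^{\geq1}$ and surjective on $H^0$.

The algebra $\operatorname{End}(X_i)$ is finite-dimensional, by the long exact sequence of the homotopy pullback. By (D4), the kernel of $\operatorname{End}(X_i)\to\operatorname{End}(S_i)\times\operatorname{End}(M_i)$ has square zero. Also, $p'$ maps the kernel of $\operatorname{End}(X_i)\to\operatorname{End}(S_i)$ into the nilpotent ideal of (ii). So the surjection $\operatorname{End}(X_i)\to\operatorname{End}(S_i)$ has nilpotent kernel. Its target is separable, so by the Wedderburn–Malcev theorem it has a unital algebra section $\rho_i$.

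Lemma 2.1, applied to the $X_i$ and $\rho_i$, gives $u:A\to\mathcal W$. The composite $pu$ induces isomorphisms $H^nA(i,j)\cong\operatorname{Hom}^n(S_i,S_j)$ in all degrees:

- for $n\ge1$, both $u$ and $p$ are bijective;
- for $n=0$, we have $p\rho_i=1$, and both sides vanish if $i\ne j$;
- for $n<0$, both sides vanish.

So $pu$ extends to a quasi-equivalence $\operatorname{tri}A\simeq\mathcal D$. Let $\widetilde F$ be the extension of $p'u$ to $\mathcal D$. Then $\widetilde FS_i\cong M_i$. Since $qp'u\cong Fpu$, (D2) gives $q\widetilde F\cong F$.

*Uniqueness.* Let $F_1,F_2$ be two such lifts. By (D2), we may restrict them to $A$. Consider the morphism of $A$-bimodules
$$U=\mathcal D'(F_1-,F_2-)\longrightarrow U'=\mathcal S(qF_1-,qF_2-).$$
Applying $H^0\mathbf R\!\operatorname{Hom}_{A^e}(A,-)$ to it gives the map $\operatorname{Hom}(F_1,F_2)\to\operatorname{Hom}(qF_1,qF_2)$. We show that this map is surjective. Let $C$ be the cone of $U\to U'$. By (i), $H^{\geq0}C=0$. It suffices to prove that $H^0\mathbf R\!\operatorname{Hom}_{A^e}(A,C)=0$.

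Put $\ell=A^0$. The category of $\ell$-bimodules is semisimple, so the normalized bar resolution of $A$ over $\ell$ is cofibrant. It computes $\mathbf R\!\operatorname{Hom}_{A^e}(A,C)$ as
$$\prod_{m\ge0}\operatorname{Hom}^\bullet_{\ell^e}\big((\Sigma A^{>0})^{\otimes_\ell m},C\big).$$
The differential is the internal differential plus a term raising $m$ by one.

The complex $(\Sigma A^{>0})^{\otimes_\ell m}$ lies in degrees $\ge0$. By semisimplicity, each factor of the product therefore has $H^0=0$ for the internal differential. The first nonzero component of a degree-zero cocycle is an internal cocycle. So it can be removed by subtracting the coboundary of an element of the same factor. These successive corrections converge in the product, and hence the cocycle is a coboundary.

An isomorphism $qF_1\cong qF_2$ thus lifts to a morphism $\theta:F_1\to F_2$. By (ii), $\theta$ is invertible at each object of $A$. So $\theta$ is an isomorphism. ∎

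**Proof of Theorem A(2).** A quasi-equivalence $f:B\to B'$ induces a quasi-equivalence $f_*:\mathcal D^b(B)\to\mathcal D^b(B')$ preserving simples, and hence induces $\operatorname{sg}f$.

Suppose that $\operatorname{sg}f\cong\operatorname{sg}g$. Then $f_*S_i\cong g_*S_i$ by Lemma 2.4(c). The uniqueness in Proposition 4.1 gives $f_*\cong g_*$. Restricting to the $P_i$ gives $f\cong g$.

Conversely, let $E:\operatorname{sg}B\to\operatorname{sg}B'$ be a quasi-equivalence with $EqS_i\cong qS'_{\sigma i}$ for a bijection $\sigma$. Lift $Eq$ to $\widetilde F$, taking $M_i=S'_{\sigma i}$. By Lemma 2.4, both quotient functors are bijective on $\operatorname{Hom}^{\ge0}$ between simples. In both derived categories, $\operatorname{Hom}^{<0}$ between simples vanishes. So $\widetilde F$ is bijective on all $\operatorname{Hom}^n(S_i,S_j)$, and it is therefore a quasi-equivalence.

It preserves simples, so it sends $P_i$ to $P'_{\sigma i}$ and restricts to a quasi-equivalence $f:B\to B'$. The isomorphisms $\mathcal D(P_i,X)\cong\mathcal D'(\widetilde FP_i,\widetilde FX)$ say that restriction along $f$ is inverse to $\widetilde F$. Thus $\widetilde F\cong f_*$, and $E\cong\operatorname{sg}f$ by (D3). ∎

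## 5. Proof of Theorem A(3)

Put $\mathcal D=\mathcal D^b(B)$, $\mathcal S=\operatorname{sg}B$ and $\nu=-\otimes^{\mathbf L}_BDB$. The functor $\nu$ sends $P_i$ to $I_i$ and is fully faithful on $\operatorname{per}B$. By self-injectivity, the bimodule $g=\Sigma^{w-1}DB$ is therefore a quasi-equivalence $B\to B$, and $\nu=\Sigma^{1-w}g_*$ is an autoequivalence of $\mathcal D$ and of $\mathcal S$.

We first prove the bimodule form of Auslander–Reiten duality:
$$\Sigma D\mathcal S(X,Y)\cong\mathcal S(Y,\nu X).\tag{5.1}$$
By (D3), there is a triangle of $\mathcal D$-bimodules
$$K(X,Y)\to\mathcal D(X,Y)\to\mathcal S(X,Y)\to,\qquad K(X,Y)=Y\otimes_B^{\mathbf L}\mathbf R\!\operatorname{Hom}_B(X,B).\tag{5.2}$$
We have $\mathbf R\!\operatorname{Hom}_B(X,B)\cong\mathbf R\!\operatorname{Hom}_B(\nu X,DB)\cong D\nu X$. By adjunction, $DK(X,Y)\cong\mathcal D(Y,\nu X)$.

It follows that $DK(Y,\nu X)\cong\mathcal D(\nu X,\nu Y)\cong\mathcal D(X,Y)$. By Hom-finiteness, $D\mathcal D(X,Y)\cong K(Y,\nu X)$. Dualizing (5.2) thus gives a triangle
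$$K(Y,\nu X)\to\mathcal D(Y,\nu X)\to\Sigma D\mathcal S(X,Y)\to .$$

Compare this with (5.2) evaluated at $(Y,\nu X)$. By the bar construction, the common first term lies in the localizing subcategory generated by the bimodules represented at pairs of perfect objects. Both third terms vanish on such pairs, so they are right orthogonal to this subcategory. Such a decomposition of the middle term is unique. Hence the third terms are isomorphic as $\mathcal D$-bimodules, and by (D3) as $\mathcal S$-bimodules. This proves (5.1).

By (5.1), the condition on $\mathcal C\simeq\mathcal S$ says that $\Sigma^{-1}\nu\cong\Sigma^{-w}$ as quasi-functors on $\mathcal S$. This means that $\operatorname{sg}g\cong\operatorname{id}$. By Theorem A(2), this is equivalent to $g\cong\operatorname{id}$, that is, to $\Sigma^{w-1}DB\cong B$. ∎

## 6. Stable equivalences

In this section $k$ is perfect, and $\Gamma,\Lambda$ are as in Theorem B. We may assume that they are basic. The following lemma is due to Rickard [R]. We include the short proof.

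**Lemma 6.1.** A stable equivalence induced by an exact functor $G:\operatorname{mod}\Gamma\to\operatorname{mod}\Lambda$ is of Morita type.

*Proof.* Write $G=-\otimes_\Gamma X$ with $X=G\Gamma$. Then ${}_\Gamma X$ is projective by exactness, and $X_\Lambda$ is projective because it is stably zero. Put $Y=\operatorname{Hom}_\Lambda(X,\Lambda)$. Then ${}_\Lambda Y$ is projective and $-\otimes_\Lambda Y$ is right adjoint to $G$. A right adjoint of an exact functor preserves injectives, so $Y_\Gamma$ is projective.

The adjunction descends to the stable categories, where its unit and counit are invertible. The unit is induced by a bimodule map $\eta:\Gamma\to X\otimes_\Lambda Y$. Let $U$ be the cone of $\eta$ in the derived category of $\Gamma^e$, and put $\bar\Gamma=\Gamma/\operatorname{rad}\Gamma$. Then $\bar\Gamma\otimes^{\mathbf L}_\Gamma U$ is perfect. So
$$U\otimes^{\mathbf L}_{\Gamma^e}\bar\Gamma^e\cong\bar\Gamma\otimes^{\mathbf L}_\Gamma U\otimes^{\mathbf L}_\Gamma\bar\Gamma$$
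has bounded cohomology. Since $k$ is perfect, $\bar\Gamma^e=\Gamma^e/\operatorname{rad}\Gamma^e$. Hence the minimal projective resolution of $U$ is bounded.

As $\Gamma^e$ is self-injective, $\eta$ is therefore a stable isomorphism of bimodules. The bimodule $\Gamma$ has no nonzero projective summand, because $\Gamma$ has no semisimple block. By Krull–Schmidt, $X\otimes_\Lambda Y\cong\Gamma\oplus(\text{projective})$. The counit is treated in the same way. ∎

**Proof of Theorem B(2).** Tensoring with a finite-dimensional bimodule that is projective on both sides gives a quasi-functor on $\mathcal D^b$ preserving perfect complexes. So a stable equivalence of Morita type comes from a quasi-equivalence.

Conversely, let $E:\operatorname{sg}\Gamma\to\operatorname{sg}\Lambda$ be a quasi-equivalence. Proposition 4.1, with $w=1$, lifts $Eq$ to $\widetilde F:\mathcal D^b(\Gamma)\to\mathcal D^b(\Lambda)$ sending simple modules to modules. By induction on length, $\widetilde F$ sends all modules to modules. So it restricts to an exact functor $\operatorname{mod}\Gamma\to\operatorname{mod}\Lambda$ inducing $H^0E$. Apply Lemma 6.1. ∎

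**Proof of Theorem B(1).** The system is finite. Indeed, the finitely many simple $\Lambda$-modules lie in the closure of a finite subfamily under extensions and summands, and then so does every object. Any further member $L$ would satisfy $\operatorname{Hom}(-,L)=0$, contrary to (S1).

Theorem A(1) now gives a basic self-injective algebra $B$ without semisimple blocks, and a quasi-equivalence $\operatorname{sg}B\to\operatorname{sg}\Lambda$ taking the simples to the given system. It is of Morita type by Theorem B(2). Uniqueness follows from Theorems B(2) and A(2); it is also a consequence of [L]. ∎

**Proof of Theorem B(3).** Let $E$ be the equivalence. By part (1), it suffices to show that the images under $E$ of the simple modules form a 1-SMS. This invariance goes back to [KL]; here is a direct proof. Only (S3) needs an argument.

In a Krull–Schmidt triangulated category, consider a triangle $Z\xrightarrow{g}X\xrightarrow{f}S\to\Sigma Z$ with $S$ indecomposable and $f\ne0$. We claim that the weak kernel $g$ of $f$ is right minimal. Otherwise $g$ kills a nonzero summand of $Z$, whose inclusion then factors through $\Sigma^{-1}S\to Z$. As $\Sigma^{-1}S$ is indecomposable, this last map is a split monomorphism, which forces $f=0$.

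Right minimal weak kernels are unique up to isomorphism, and equivalences of categories preserve them. So for any such triangle in $\underline{\operatorname{mod}}\,\Gamma$, the object $EX$ is an extension of $ES$ by $EZ$.

Now let $X$ be an indecomposable non-projective $\Gamma$-module, and let $f:X\to S$ be a surjection onto a simple module. Then $f$ is stably nonzero, since otherwise $X$ would surject onto the projective cover of $S$. Its kernel $Z$ has smaller length than $X$. Induction on length proves (S3). ∎

**Proof of Corollary C.** Semisimple blocks may be discarded. Clearly (1) implies (2), and (2) implies (3) by Theorem B(1). By the preceding proof, a stable equivalence between self-injective algebras sends the simples to a 1-SMS. So (3) implies the conjecture for self-injective algebras. Martínez-Villa [MV] proved that the conjecture for self-injective algebras implies it for all finite-dimensional algebras. This gives (1). ∎

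## 7. Separability cannot be dropped

Let $k=\mathbb F_2(a)$, let $f=x^2+a$, and let $K=k[x]/(f)$, an inseparable field extension of $k$. Consider the commutative dg algebra
$$R=k[x,e^{\pm1}],\qquad |x|=0,\quad |e|=-1,\quad dx=0,\quad de=f.$$
Its cohomology is the graded field $K[e^{\pm2}]$. So every object of $\operatorname{per}R$ is a finite sum of copies of $R$ and $\Sigma R$, and $\{R\}$ is a 2-SMS.

**Proposition 7.1.** The dg category $\operatorname{per}R$ is not quasi-equivalent over $k$ to $\operatorname{sg}B$ for any 2-self-injective $B$.

*Proof.* Suppose it is, and let $S$ be a simple $B$-module. By Lemma 2.4(c), $S$ is indecomposable in $\operatorname{sg}B$, so it corresponds to $R$ or $\Sigma R$. Let $E$ be a cofibrant model of the derived endomorphism algebra of $S$. Then $H^{<0}E=0$, and the quotient functor gives a dg algebra map $\varphi:E\to R$ that is bijective on $H^0$.

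Choose a cocycle $\xi\in E^0$ with $\varphi(\xi)=x+fg$ for some $g\in k[x]$. Then $\xi^2+a=d\eta$ for some $\eta\in E^{-1}$. The element $\xi\eta+\eta\xi$ is a cocycle of degree $-1$, so it equals $d\zeta$ for some $\zeta$. In characteristic two,
$$c=\eta^2+\xi\zeta+\zeta\xi$$
is then a cocycle of degree $-2$, and hence a coboundary.

On the other hand, $d\varphi(\eta)=f+f^2g^2$ forces $\varphi(\eta)=(1+fg^2)e$. Since $R$ is commutative, $\varphi(c)=(1+fg^2)^2e^2$. This represents the nonzero class $e^2$, a contradiction. ∎
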